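\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\defn}[1]{{\bfseries #1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vt}{\mathbf{t}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\es}{\varnothing}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{^{\uparrow}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Bin}{Bin}

\title{Rainbow and Ramsey--Tur\'an problems\\ for hypergraph matchings of every size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that any $t$ hypergraphs of uniformity $k$ on $n$ vertices, each larger than a union of $t-1$ stars, have a rainbow matching if $n\ge(7t+2)k/3$, and also if $n\ge((4t+2)/3+\eps)k$ and $n\ge n_0(t,\eps)$. For every fixed $t\ge3$ and large $k$, the second bound improves Frankl's range $n\ge(2t-1)k-t+1$ for the Erd\H{o}s Matching Conjecture, and it does so for the stronger rainbow conjecture. In the same range we solve the Ramsey--Tur\'an problem for hypergraph matchings with any fixed number of colours. We also prove the Aharoni--Howard conjecture on rainbow matchings in $k$-partite hypergraphs for all parameters. The proofs rest on an algorithm that hands out vertices while controlling a convex potential.
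\end{abstract}

\section{Introduction}

The Erd\H{o}s--Gallai Theorem~\cite{EG} determines how many edges force a matching of a given size in a graph. Keevash and Michaeli~\cite{KM} recently extended it to clique counts in edge-coloured graphs, and asked what can be said for hypergraphs. The Gallai--Edmonds decomposition behind their proof is not available there, and the case of one colour is already the Erd\H{o}s Matching Conjecture~\cite{Erd}. This paper develops a different method, which treats matchings of every size, with or without colours.

A \defn{$k$-graph} on $[n]=\{1,\dots,n\}$ is a family of $k$-element subsets of $[n]$, called edges, where $k\ge1$. A \defn{matching} is a set of pairwise disjoint edges. A \defn{rainbow matching} for set families $\cF_1,\dots,\cF_t$ is a choice of pairwise disjoint sets $A_j\in\cF_j$, one for each $j\in[t]$. We write $\cS_{n,k,s}$ for the $k$-graph of all $k$-sets meeting $[s]$, so that
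\[
  |\cS_{n,k,s}|=\binom nk-\binom{n-s}{k}.
\]
Our main result is a Tur\'an theorem for rainbow matchings.

\begin{theorem}\label{thm:rainbow}
Let $t\ge2$ and $\eps>0$. Let $\cF_1,\dots,\cF_t$ be $k$-graphs on $[n]$, each with more than $\binom nk-\binom{n-t+1}{k}$ edges. Then they have a rainbow matching, provided that either
\begin{enumerate}
  \item[(a)] $n\ge(7t+2)k/3$, or
  \item[(b)] $n\ge\big((4t+2)/3+\eps\big)k$ and $n\ge n_0(t,\eps)$.
\end{enumerate}
\end{theorem}

Taking the $\cF_j$ to be equal proves the Erd\H{o}s Matching Conjecture in range (b). The conjecture concerns all $n\ge tk$, so we do not settle it: a factor of about $4/3$ remains.

Our second result addresses the question from~\cite{KM}. For a vector $\vt=(t_1,\dots,t_q)$ of positive integers, let $\Lambda_\vt=\sum_j(t_j-1)$. Call a $k$-graph \defn{$\vt$-free} if it is a union $\cF_1\cup\dots\cup\cF_q$ in which no $\cF_j$ has a matching of size $t_j$.

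\begin{theorem}\label{thm:rt}
Fix $\vt$ and $\eps>0$, and let $t=\max_jt_j$. Suppose that $n\ge((4t+2)/3+\eps)k$ and $n\ge n_0(\vt,\eps)$. Then every $\vt$-free $k$-graph on $[n]$ has at most $\binom nk-\binom{n-\Lambda_\vt}{k}$ edges, with equality only for copies of $\cS_{n,k,\Lambda_\vt}$.
\end{theorem}

Both theorems come from an inequality for product measures. An \defn{up-set} is a family of subsets of a finite set $V$ that is closed under taking supersets. A \defn{$p$-random set} contains each element of $V$ independently with probability $p$. The \defn{miss probability} $\lambda_p(\cF)$ is the probability that a $p$-random set is not in $\cF$.

\begin{theorem}\label{thm:biased}
Let $t\ge1$ and $0<p\le3/(4t+2)$. If $\cF_1,\dots,\cF_t$ are up-sets on $V$ with $\lambda_p(\cF_j)<(1-p)^{t-1}$ for all $j$, then they have a rainbow matching.
\end{theorem}

For partite hypergraphs our method loses nothing, and proves a conjecture of Aharoni and Howard~\cite{AH} in full. We view a $k$-partite $k$-graph with parts of size $n$ as a subset of $[n]^k$, so two edges are disjoint when they differ in every coordinate.

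\begin{theorem}\label{thm:partite}
For all $n,k,t\ge1$, any $\cF_1,\dots,\cF_t\subseteq[n]^k$ that each have more than $(t-1)n^{k-1}$ edges have a rainbow matching.
\end{theorem}

\paragraph{Sparse construction}
If every $\cF_j$ consists of all edges meeting the same $t-1$ vertices (in the partite case, from one part), then there is no rainbow matching. So the size conditions in Theorems~\ref{thm:rainbow}, \ref{thm:biased} and~\ref{thm:partite} are sharp. For Theorem~\ref{thm:rt}, split $[\Lambda_\vt]$ into sets $S_j$ of size $t_j-1$, and let $\cF_j$ consist of the edges meeting $S_j$.

\paragraph{Dense construction}
The complete $k$-graph on $tk-1$ vertices has no matching of size $t$. The Erd\H{o}s Matching Conjecture asserts that for $n\ge tk$ the larger of this $k$-graph and $\cS_{n,k,t-1}$ is extremal.

\subsection{Discussion and related results}

Frankl~\cite{Fra13} proved the Erd\H{o}s Matching Conjecture for $n\ge(2t-1)k-t+1$. Frankl and Kupavskii~\cite{FK} replaced the leading constant $2$ by $5/3$ when $t$ exceeds an absolute constant. For fixed $k$ and large $t$, Cao, Liu and Zhang~\cite{CLZ} reached $n\ge(k+1)(t-1)$, and Chi, Sun and Wang~\cite{CSW} then proved the conjecture for all $n$. These last two results do not apply when $t$ is fixed and $k$ grows. In that regime Theorem~\ref{thm:rainbow}(b) improves on~\cite{Fra13} and~\cite{FK} for every $t\ge3$.

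The rainbow conjecture was posed by Aharoni and Howard~\cite{AH} and by Huang, Loh and Sudakov~\cite{HLS}, who proved it for $n>3k^2t$. Keevash, Lifshitz, Long and Minzer~\cite{KLLM} proved it for $n\ge Ctk$ with an unspecified constant $C$. Kupavskii~\cite{Kup} obtained the constant $3e$ for $t>10^7$, and Lu, Wang and Yu~\cite{LWY} obtained the constant $2$ for sufficiently large $t$. Theorem~\ref{thm:rainbow}(a) has no largeness assumption on any parameter. The partite conjecture was proved for $k\le3$ in~\cite{AH}, and for $t\ge470$ by Kiselev and Kupavskii~\cite{KK}.

When every $t_j=2$, the problem in Theorem~\ref{thm:rt} asks for the largest union of $q$ intersecting families. It was studied by Frankl and F\"uredi~\cite{FF} and by Ellis and Lifshitz~\cite{EL}, whose range $n\ge(2+\eps)k$ is better than ours in that case.

Several of our ingredients have precedents. Choosing moves by a potential goes back to Erd\H{o}s and Selfridge~\cite{ES}. Shifting and passing to traces are standard, see~\cite{Fra87}. Our route from product measures to an exact uniform result, through stability and an expansion estimate, follows Ellis, Keller and Lifshitz~\cite{EKL}, and Lemma~\ref{lem:stab} is a qualitative stability statement of their type. The new ingredients are the two potentials and the analysis of the allocation steps.

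\subsection{Proof outline}

We regard the families as players who compete for vertices. The argument has three stages.
\begin{enumerate}
\item
We give each player a \emph{cost}, which is a convex function of her miss probability (Section~\ref{sec:single}). If her family consists of the sets meeting $s\le t-1$ given vertices, then her cost is proportional to $1/(s+1)$. Thus the total cost is exactly at its permitted limit in the sparse construction.
\item
We hand out the vertices one at a time, each to the player whose cost it lowers most (Section~\ref{sec:alg}). To see that the total cost stays below the limit, we replace one step by a continuous flow and prove a differential inequality. At the end, every player holds a member of her family.
\item
We transfer the result to $k$-graphs (Section~\ref{sec:uniform}). A comparison of likelihood ratios gives Theorem~\ref{thm:rainbow}(a). A stability argument gives Theorems~\ref{thm:rainbow}(b) and~\ref{thm:rt}.
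\end{enumerate}
In the partite setting (Section~\ref{sec:partite}) we allocate a whole part in one step, using a different cost.

\section{Single-family estimates}\label{sec:single}

This section collects the facts that concern one family at a time. For a family $\cF$ on $V$, write $\cF\up$ for the up-set it generates, and write $\mu_p(\cF)=1-\lambda_p(\cF)$. For $v\in V$, the \defn{sections} of $\cF$ at $v$ are
\[
  \cF^0=\{A\subseteq V\sm\{v\}:A\in\cF\},\qquad
  \cF^1=\{A\subseteq V\sm\{v\}:A\cup\{v\}\in\cF\}.
\]
We have $\lambda_p(\cF)=(1-p)\lambda_p(\cF^0)+p\lambda_p(\cF^1)$. If $\cF$ is an up-set then so are its sections, and $\lambda_p(\cF^1)\le\lambda_p(\cF^0)$.

\subsection{Shadows}

A \defn{down-set} is the complement of an up-set. For a down-set $\cG$, let $\cG_i$ denote its members of size $i$. We use the Kruskal--Katona Theorem in the form due to Lov\'asz~\cite[Problem 13.31]{Lov}.

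\begin{theorem}[Kruskal--Katona]\label{thm:kk}
If $\cG$ is a down-set with $|\cG_j|=\binom xj$, where $j\ge1$ and $x\ge j$ is real, then $|\cG_i|\ge\binom xi$ for $0\le i\le j$.
\end{theorem}

Given a ground set of size $N$, let $\pi_d(\ell)=\prod_{i=0}^{d-1}\frac{\ell-i}{N-i}$. This is the probability that a uniformly random $\ell$-set contains a given $d$-set.

\begin{corollary}[Shadows]\label{cor:kk}
\leavevmode
\begin{enumerate}
\item Let $\cG$ be a down-set, and let $y\ge0$ and $1\le i\le j$ be integers. If $|\cG_j|>\binom yj$ then $|\cG_i|>\binom yi$.
\item Let $0\le d\le k\le\ell\le N$, and let $\cH$ be a family of at least $\binom{N-d}{k-d}$ sets of size $k$ on $N$ vertices. Then a uniformly random $\ell$-set contains a member of $\cH$ with probability at least $\pi_d(\ell)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), write $|\cG_j|=\binom xj$ with $x\ge j$. Then $x>y$, so $|\cG_i|\ge\binom xi>\binom yi$. For (2), apply Theorem~\ref{thm:kk} to the down-set generated by the complements of the members of $\cH$. It has at least $\binom{N-d}{N-\ell}=\binom{N-d}{\ell-d}$ members of size $N-\ell$.
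\end{proof}

\subsection{Changing the bias}

The following inequality is well known; we include the proof for its equality case.

\begin{lemma}[Bias]\label{lem:bias}
Let $0<p<p'<1$ and $\rho=\log(1-p)/\log(1-p')$. For $0\le a\le b$ we have
\begin{equation}\label{eq:twopoint}
  (1-p)b^\rho+pa^\rho\ge\big((1-p')b+p'a\big)^\rho,
\end{equation}
with equality only if $a=0$ or $a=b$. Moreover, $\lambda_p(\cF)\ge\lambda_{p'}(\cF)^\rho$ for every up-set $\cF$.
\end{lemma}

\begin{proof}
By scaling, assume $b=1$. As $0<\rho<1$, the function $(1-p+pa^\rho)^{1/\rho}$ has the strictly decreasing derivative $p(p+(1-p)a^{-\rho})^{1/\rho-1}$. It is therefore strictly concave, and it agrees with $1-p'+p'a$ at $a=0$ and $a=1$. This proves the first statement. The second follows by induction on $|V|$, applying \eqref{eq:twopoint} to the sections.
\end{proof}

We also need Harris's inequality~\cite{Har}, which gives $\lambda_p(\cF\cup\cF')\ge\lambda_p(\cF)\lambda_p(\cF')$ for up-sets, and a theorem of Talagrand~\cite{Tal}. The \defn{influence} of $v$ is $\lambda_p(\cF^0)-\lambda_p(\cF^1)$, where the sections are taken at $v$.

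\begin{theorem}[Talagrand]\label{thm:tal}
For every $\zeta>0$ there is $c>0$ such that the following holds for $p\in[\zeta,1-\zeta]$. If $\cF$ is an up-set whose largest influence is $I>0$, then
\[
  -\tfrac{d}{dp}\lambda_p(\cF)\ge c\,\lambda_p(\cF)\,\mu_p(\cF)\log(1/I).
\]
\end{theorem}

\subsection{The cost function}

Define $U:[0,1)\to[0,\infty)$ by
\[
  U(x)=\begin{cases} ex & \text{if } x\le1/e,\\ 1/\log(1/x) & \text{if } x\ge1/e.\end{cases}
\]
Then $U$ is continuously differentiable, strictly increasing and convex. Its inverse is $m(w)/e$, where $m(w)=w$ for $w\le1$ and $m(w)=e^{1-1/w}$ for $w\ge1$.

In the next lemma, $g$ should be read as a player's gain from receiving a vertex, and $v$ as the rate at which her cost grows if she is refused it.

\begin{lemma}[Growth]\label{lem:growth}
Let $0\le a\le x<1$, and write $w=U(x)$, $\alpha=U(a)$, $g=w-\alpha$ and $v=U'(x)(x-a)$. Then
\begin{enumerate}
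\item $g\le v\le g\max\{1,w\}$;
\item if $g\le1$ then $v\le g\left(1+\dfrac{\alpha}{4-3g}\right)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w\le1$ or $g=0$ then $v=g$, and both parts hold. So assume $w>1$ and $g>0$, in which case
\[
  v=w^2\big(1-m(\alpha)/m(w)\big).
\]
Convexity of $U$ gives $v\ge g$. As $m$ is concave with $m(0)=0$, we have $m(\alpha)/m(w)\ge\alpha/w$, so $v\le wg$. This settles (1). Now let $g\le1$.

\emph{Case $\alpha\ge1$.} Here $m(\alpha)/m(w)=e^{-y}$ with $y=g/(\alpha w)$. Using $1-e^{-y}\le y/(1+y/2)$, we obtain
\[
  \frac vg-1\le\frac{w^2}{\alpha w+g/2}-1\le\frac g\alpha\Big(1-\frac1{2w}\Big).
\]
As $w\le2\alpha$ and $\alpha\ge1$, we have $1-1/(2w)\le1-1/(4\alpha)\le3\alpha/4$. Hence $v/g-1\le3g/4$. This is at most $\alpha/(4-3g)$, because $g(4-3g)\le4/3$.

\emph{Case $\alpha<1$.} Put $\xi=w-1$, $h=1-g$ and $z=\xi/w$. Then $\alpha=\xi+h$ and $0<z<1/2$. We have
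\[
  m(\alpha)/m(w)=\alpha e^{-z}\ge\alpha(1-z+cz^2),\qquad\text{where } c=\tfrac12-\tfrac z6.
\]
Since $1-z=1/w$, this gives $v\le wg-c\alpha\xi^2$. So it suffices to show that $\xi-\alpha/(1+3h)\le c\alpha\xi^2/(1-h)$, or equivalently
\begin{equation}\label{eq:poly}
  h(1-h)(3\xi-1)\le c\,\xi^2(\xi+h)(1+3h).
\end{equation}
This is clear if $\xi\le1/3$. If $\xi>1/3$ then
\[
  (\xi+h)(1+3h)\ge\tfrac13(1+3h)^2\ge\tfrac{16}3h(1-h),
\]
where the last step is $(5h-1)^2\ge0$. It remains to check that $\frac{16}3c\,\xi^2\ge3\xi-1$. If $\xi\le3/4$ then $c\ge3/7$, and $\frac{16}7\xi^2\ge\frac94\xi^2\ge3\xi-1$. If $\xi\ge3/4$ then $c\ge5/12$, and
\[
  \tfrac{20}9\xi^2-3\xi+1=\tfrac19(4\xi-3)(5\xi-3)\ge0.
\]
This proves \eqref{eq:poly}, settling (2).
\end{proof}

\section{The main algorithm}\label{sec:alg}

Throughout this section we fix $t$ and $p$ such that
\[
  L:=\log\frac1{1-p}\quad\text{satisfies}\quad 0<tL\le\frac34.
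\]
The \defn{cost} of an up-set $\cF$ is $u(\cF)=U\big((1-p)\lambda_p(\cF)\big)$. Say that a sequence $(\cF_1,\dots,\cF_t)$ of up-sets on $V$ is \defn{affordable} if $\sum_ju(\cF_j)<1/L$. We will show that Algorithm~\ref{alg:allocate} finds a rainbow matching in any affordable sequence.

\begin{algorithm}
\caption{Allocation}\label{alg:allocate}
\begin{algorithmic}
\Procedure{Allocate}{$\cF_1,\dots,\cF_t$}
  \State $A_1,\dots,A_t\gets\es$
  \For{each vertex $v$ in turn}
    \State take the sections $\cF_j^0,\cF_j^1$ at $v$, for $j\in[t]$
    \State choose $i\in[t]$ maximising $u(\cF_i^0)-u(\cF_i^1)$
    \State $A_i\gets A_i\cup\{v\}$ and $\cF_i\gets\cF_i^1$
    \State $\cF_j\gets\cF_j^0$ for all $j\ne i$
  \EndFor
  \State \Return $A_1,\dots,A_t$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{One step}

\begin{lemma}[Allocation]\label{lem:step}
Each step of Algorithm~\ref{alg:allocate} takes an affordable sequence to an affordable sequence.
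\end{lemma}

\begin{proof}
Let $a_j=(1-p)\lambda_p(\cF_j^1)$ and $b_j=(1-p)\lambda_p(\cF_j^0)$, so that $0\le a_j\le b_j<1$. For $\tau\in[0,L]$ define
\[
  x_j(\tau)=a_j+(b_j-a_j)e^{\tau-L},\qquad w_j=U(x_j),\qquad g_j=w_j-U(a_j).
\]
Then $w_j(0)=u(\cF_j)$ and $w_j(L)=u(\cF_j^0)$. Also $w_j$ and $g_j$ have the common derivative $v_j=U'(x_j)(x_j-a_j)$. Put
\[
  W=\sum_jw_j,\qquad g=\max_jg_j,\qquad \Phi(\tau)=W-\frac1L-\frac\tau Lg.
\]
The hypothesis says that $\Phi(0)<0$. The total cost after the step is $W(L)-g(L)$, so we need to show that $\Phi(L)<0$.

The function $g$ is Lipschitz. Consider $\tau\in(0,L)$ at which it is differentiable, and choose $i$ with $g_i(\tau)=g(\tau)$. Then $g'=v_i$, so
\begin{equation}\label{eq:phi}
  \Phi'=W'-\frac gL-\frac\tau Lv_i.
\end{equation}

\emph{Case $g\le1$.} Let $B=1/(4-3g)$, and note that $Bg\le1$. By Lemma~\ref{lem:growth}(2), for every $j$ we have
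\[
  v_j\le g_j\big(1+B(w_j-g_j)\big)\le g\big(1+B(w_j-g)\big).
\]
Here the second inequality holds because the difference of its two sides is $(g-g_j)\big(1-Bg+B(w_j-g_j)\big)\ge0$. Now $1-Bg=\frac43(1-B)$ and $\frac43t\le1/L$. Summing over $j$ therefore gives
\[
  W'\le g\Big(\frac{1-B}L+BW\Big)=\frac gL+Bg\Big(\Phi+\frac\tau Lg\Big).
\]
By Lemma~\ref{lem:growth}(1) we have $v_i\ge g\ge Bg^2$. So \eqref{eq:phi} yields $\Phi'\le Bg\,\Phi$.

\emph{Case $g>1$.} We first note that $v_j\le gw_j$ for every $j$. Indeed, Lemma~\ref{lem:growth}(1) gives $v_j\le g_jw_j$ if $w_j\ge1$, and $v_j\le g_j\le w_j$ otherwise. Let $D=gw_i-v_i\ge0$. Then $W'\le gW-D$, and \eqref{eq:phi} yields
\[
  \Phi'\le g\Phi+\frac\tau L(g^2-v_i)-D.
\]
As $w_i\ge g$, we have $g^2-v_i\le D$. Since $\tau\le L$, we deduce $\Phi'\le g\Phi$.

Thus $\Phi'\le\beta\Phi$ almost everywhere, for some bounded continuous function $\beta$. Hence $\Phi(\tau)\exp(-\int_0^\tau\beta)$ is non-increasing, and $\Phi(L)<0$.
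\end{proof}

\subsection{Termination}

\begin{theorem}\label{thm:afford}
Every affordable sequence has a rainbow matching.
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg:allocate}. The sets $A_j$ are pairwise disjoint. At the end the ground set is empty, and the $j$th family is $\{\es\}$ if $A_j$ belongs to the original $\cF_j$, and is empty otherwise. The empty family has cost $U(1-p)=1/L$. By Lemma~\ref{lem:step} the final sequence is affordable, so none of its families is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biased}]
Let $y=3/(4t)$. As $p\le3/(4t+2)$ and $y\le1$, we have
\[
  \frac1{1-p}\le1+\frac y{1-y/3}\le1+y+\frac{y^2}2\le e^y,
\]
so $tL\le3/4$. Each $\cF_j$ has cost less than $U((1-p)^t)=1/(tL)$. Hence the sequence is affordable, and Theorem~\ref{thm:afford} applies.
\end{proof}

\section{Proofs of Theorems~\ref{thm:rainbow} and~\ref{thm:rt}}\label{sec:uniform}

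A $k$-graph on $[n]$ is \defn{shifted} if replacing a vertex of an edge by a smaller vertex outside that edge always gives an edge. Applying the usual shifts to $\cF_1,\dots,\cF_t$ simultaneously preserves their sizes and cannot create a rainbow matching, see~\cite{Fra87,HLS}. So in Theorem~\ref{thm:rainbow} we may assume that all the families are shifted.

\subsection{Traces}

\begin{proof}[Proof of Theorem~\ref{thm:rainbow}(a)]
Put $s=t-1$, $m=tk$ and $p=3/(4t+2)$, so that $n-m\ge k/p$. Let $\cF_j'$ be the up-set on $[m]$ generated by the traces $A\cap[m]$ with $A\in\cF_j$.

It suffices to find a rainbow matching for the $\cF_j'$. Indeed, this gives pairwise disjoint traces, which we can extend to pairwise disjoint $k$-subsets of $[m]$. These belong to the respective $\cF_j$ by shiftedness. By Theorem~\ref{thm:biased}, we only need to show that $\lambda_p(\cF_j')<(1-p)^s$ for each $j$.

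Fix $j$, and let $\cG$ be the down-set of subsets of $[m]$ not in $\cF_j'$. For $0\le i\le m$ write
\[
  \Delta_i=\binom{m-s}i-|\cG_i|,\qquad y_i=\binom{n-m}{k-i},\qquad z_i=p^i(1-p)^{m-i}.
\]
Every $k$-set with trace in $\cG$ is a non-edge of $\cF_j$, and there are fewer than $\binom{n-s}k=\sum_iy_i\binom{m-s}i$ non-edges. Hence $\sum_iy_i\Delta_i>0$.

Let $i_0$ be least with $\Delta_{i_0}>0$, noting that $i_0\le k$. Then $\Delta_i\ge0$ for all $i\ge i_0$. This follows from Corollary~\ref{cor:kk}(1) if $i_0\ge1$, while if $i_0=0$ then $\cG$ is empty. Next, the ratio $y_i/z_i$ is non-increasing in $i$. Indeed, $y_i=0$ for $i>k$, and for $i<k$ we have
\[
  \frac{y_{i+1}}{y_i}=\frac{k-i}{n-m-k+i+1}\le\frac k{k/p-k}=\frac p{1-p}=\frac{z_{i+1}}{z_i}.
\]
Comparing term by term, we obtain
\[
  0<\sum_iy_i\Delta_i\le\frac{y_{i_0}}{z_{i_0}}\sum_iz_i\Delta_i
   =\frac{y_{i_0}}{z_{i_0}}\big((1-p)^s-\lambda_p(\cF_j')\big).\qedhere
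\]
\end{proof}

\subsection{Stability}

From now on in this section we work with sequences of families as $n\to\infty$, and we pass to subsequences freely. For a set $S$, write $\cF[\bar S]=\{A\in\cF:A\cap S=\es\}$, viewed as a family on the original ground set.

\begin{lemma}[Stability]\label{lem:stab}
Fix an integer $s\ge0$ and $0<p<1$, and let $p'$ vary in a fixed compact subinterval of $(p,1)$. Suppose that $\cF$ is an up-set with
\[
  \lambda_p(\cF)\le(1-p)^s+o(1)\qquad\text{and}\qquad\lambda_{p'}(\cF)\ge(1-p')^s-o(1).
\]
Then along a subsequence there is an $s$-set $S$ with $\mu_p(\cF[\bar S])=o(1)$.
\end{lemma}

\begin{proof}
We use induction on $s$. If $s=0$ then $\lambda_p(\cF)\ge\lambda_{p'}(\cF)=1-o(1)$, as required. Let $s\ge1$.

By the mean value theorem, there is $p''\in[(p+p')/2,p']$ at which the derivative of the miss probability has absolute value at most $2/(p'-p)$. By Lemma~\ref{lem:bias} we have $\lambda_{p''}(\cF)\ge(1-p'')^s-o(1)$. So we may replace $p'$ by $p''$, and assume that the derivative at $p'$ is bounded.

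Now $\lambda_{p'}(\cF)$ is bounded away from $0$ and $1$. By Theorem~\ref{thm:tal}, some vertex $v$ has influence at $p'$ bounded away from $0$. Take the sections at $v$, and let $a=\lambda_{p'}(\cF^1)$ and $b=\lambda_{p'}(\cF^0)$. By Lemma~\ref{lem:bias},
\[
  (1-p)^s+o(1)\ge\lambda_p(\cF)\ge(1-p)b^\rho+pa^\rho\ge\big((1-p')b+p'a\big)^\rho\ge(1-p)^s-o(1).
\]
Pass to a subsequence on which $a$, $b$ and $p'$ converge. The limits give equality in \eqref{eq:twopoint}, and $b-a$ is bounded away from $0$, so $a=o(1)$. It follows that
\[
  \lambda_{p'}(\cF^0)\ge(1-p')^{s-1}-o(1),\qquad
  \lambda_p(\cF^0)\le\frac{\lambda_p(\cF)}{1-p}\le(1-p)^{s-1}+o(1).
\]
We apply the induction hypothesis to $\cF^0$, and add $v$ to the resulting set.
\end{proof}

\subsection{Expansion}

Fix $t$ and $\eps$, and suppose that $n\ge((4t+2)/3+\eps)k$. We also fix $p$ and $p'$ with
\[
  \frac1{(4t+2)/3+\eps}<p<p'=\frac3{4t+2}.
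\]
Then a $p$-random or $p'$-random subset of $n-O(1)$ vertices has at least $k$ elements with probability $1-o(1)$. By Corollary~\ref{cor:kk}(1), if $s$ is fixed and $\cF$ is a $k$-graph on $[n]$ with $|\cF|\ge|\cS_{n,k,s}|$, then $\cF\up$ misses at most $\binom{n-s}j$ sets of each size $j\ge k$. Therefore
\begin{equation}\label{eq:upper}
  \lambda_p(\cF\up)\le(1-p)^s+o(1)\qquad\text{and}\qquad\lambda_{p'}(\cF\up)\le(1-p')^s+o(1).
\end{equation}

The \defn{density} of a family of $k'$-subsets of an $N$-set is its size divided by $\binom N{k'}$.

\begin{lemma}[Expansion]\label{lem:expand}
Let $Y\subseteq[n]$ have size $N=n-O(1)$. Consider a bounded number of families $\cH$ on $Y$, each $k$-uniform or $(k-1)$-uniform, and each with $\mu_p(\cH\up)=o(1)$. Suppose that their largest density $\gamma$ is positive. Then there is $\omega\to\infty$ such that one of these families has the following property. For all $\ell$ with $N-(t-1)k\le\ell\le N$, a uniformly random $\ell$-subset of $Y$ contains one of its members with probability at least $\omega\gamma N/k$.
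\end{lemma}

\begin{proof}
Define the \emph{depth} of a non-empty $k'$-uniform family $\cH$ to be the least $d\in\{0,\dots,k'\}$ with $|\cH|\ge\binom{N-d}{k'-d}$. Choose $\cH$ of least depth $d$ among the non-empty families. By Corollary~\ref{cor:kk}(2), a random $\ell$-set with $\ell\ge k$ contains a member of $\cH$ with probability at least $\pi_d(\ell)$. Averaging over $\ell\sim\Bin(N,p)$ gives $\mu_p(\cH\up)\ge p^d-o(1)$, so $d\to\infty$.

We have $d\le k$, and $\gamma\le\pi_{d-1}(k)$ by minimality of $d$. As $n\ge(t+1+\eps)k$, there is a constant $c>0$ such that, for large $n$, every $\ell$ in the stated range is at least $\max\{2k,cN\}$. For such $\ell$,
\[
  \frac{\pi_d(\ell)}{\pi_{d-1}(k)}
  =\frac{\ell-d+1}{N-d+1}\prod_{i=0}^{d-2}\frac{\ell-i}{k-i}
  \ge\frac\ell{2N}\Big(\frac\ell k\Big)^{d-1}
  \ge c^2\,2^{d-3}\,\frac Nk.
\]
So we can take $\omega=c^22^{d-3}$.
\end{proof}

\subsection{The exact bounds}

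\begin{proof}[Proof of Theorem~\ref{thm:rainbow}(b)]
Suppose that there are shifted counterexamples with $n\to\infty$. Let $s=t-1$, and consider the costs of the $\cF_j\up$ at bias $p'$, with $L=\log(1/(1-p'))$. By \eqref{eq:upper}, each cost is at most $1/(tL)+o(1)$. By Theorem~\ref{thm:afford}, their sum is at least $1/L$. So each cost is $1/(tL)+o(1)$, which means that $\lambda_{p'}(\cF_j\up)=(1-p')^s+o(1)$.

By \eqref{eq:upper} and Lemma~\ref{lem:stab}, there are $s$-sets $S_j$ with $\mu_p(\cF_j\up[\bar S_j])=o(1)$. We may take every $S_j$ to be $S=[s]$. Indeed, by shiftedness, a permutation exchanging $S\sm S_j$ with $S_j\sm S$ maps $\cF_j\up[\bar S]$ into $\cF_j\up[\bar S_j]$.

Let $Y=[n]\sm S$ and $N=|Y|$, and let $\cH_j$ be the $k$-graph on $Y$ induced by $\cF_j$. Then $\mu_p(\cH_j\up)=o(1)$. Let $\gamma$ be the largest density of the $\cH_j$. As $|\cF_j|>|\cS_{n,k,s}|$, the number of non-edges of $\cF_j$ that meet $S$ is less than $|\cH_j|\le\gamma\binom Nk$. In particular $\gamma>0$. Moreover, for each $i\in S$, a uniformly random $(k-1)$-set $B\subseteq Y$ satisfies
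\begin{equation}\label{eq:missing}
  \PP\big(B\cup\{i\}\notin\cF_j\big)\le\gamma\binom Nk\Big/\binom N{k-1}\le\gamma N/k.
\end{equation}

Relabel the families so that $\cH_t$ is the one provided by Lemma~\ref{lem:expand}. Partition $Y$ uniformly at random into $(k-1)$-sets $B_1,\dots,B_s$ and a remainder $Z$. With probability at least $\omega\gamma N/k$, the set $Z$ contains an edge of $\cF_t$. By \eqref{eq:missing}, the probability that $B_j\cup\{j\}\notin\cF_j$ for some $j\le s$ is at most $s\gamma N/k$. Once $\omega>s$, some partition gives a rainbow matching, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rt}]
Write $s_j=t_j-1$ and $\Lambda=\Lambda_\vt$. Suppose that for arbitrarily large $n$ there is a $k$-graph $\cF=\cF_1\cup\dots\cup\cF_q$ in which no $\cF_j$ has a matching of size $t_j$, such that $|\cF|\ge|\cS_{n,k,\Lambda}|$ and $\cF$ is not a copy of $\cS_{n,k,\Lambda}$.

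Applying Theorem~\ref{thm:biased} to $t_j$ copies of $\cF_j\up$ gives
\[
  \lambda_p(\cF_j\up)\ge(1-p)^{s_j}\qquad\text{and}\qquad\lambda_{p'}(\cF_j\up)\ge(1-p')^{s_j}.
\]
By Harris's inequality and \eqref{eq:upper},
\[
  \prod_j\lambda_p(\cF_j\up)\le\lambda_p(\cF\up)\le(1-p)^\Lambda+o(1).
\]
Hence $\lambda_p(\cF_j\up)=(1-p)^{s_j}+o(1)$ for every $j$. By Lemma~\ref{lem:stab} there are sets $S_j$ of size $s_j$ with $\mu_p(\cF_j\up[\bar S_j])=o(1)$. Let $S=\bigcup_jS_j$. Then $\lambda_p(\cF\up)\ge(1-p)^{|S|}-o(1)$, so $|S|=\Lambda$ for large $n$. Thus the $S_j$ are pairwise disjoint.

Let $Y=[n]\sm S$ and $N=|Y|$. For $j\in[q]$ and $R\subseteq S\sm S_j$ with $|R|\le1$, define
\[
  \cH_{j,R}=\{B\subseteq Y:B\cup R\in\cF_j\}.
\]
We have $p^{|R|}(1-p)^{\Lambda-|R|}\mu_p(\cH_{j,R}\up)\le\mu_p(\cF_j\up[\bar S_j])=o(1)$. Let $\gamma$ be the largest density of these families. Some edge of $\cF$ avoids $S$, so $\gamma>0$. Let $\cH_{j,R}$ be the family provided by Lemma~\ref{lem:expand}.

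Partition $Y$ uniformly at random into $(k-1)$-sets $B_i$, for $i\in S_j$, and a remainder $Z$. If $Z$ contains a member of $\cH_{j,R}$, then $B_i\cup\{i\}\notin\cF_j$ for some $i\in S_j$, as otherwise $\cF_j$ has a matching of size $t_j$. So at least $\omega\gamma\frac Nk\binom N{k-1}$ of the $k$-sets $B\cup\{i\}$ with $i\in S_j$ and $B\subseteq Y$ are missing from $\cF_j$.

If such a set lies in $\cF_{j'}$ with $j'\ne j$, then $B\in\cH_{j',\{i\}}$. So at most $q\Lambda\gamma\binom N{k-1}$ of them lie in $\cF$. Also, at most $q\gamma\binom Nk\le q\gamma\frac Nk\binom N{k-1}$ edges of $\cF$ avoid $S$. As $N\ge k$, we conclude that
\[
  |\cF|-|\cS_{n,k,\Lambda}|\le(q+q\Lambda-\omega)\,\gamma\,\frac Nk\binom N{k-1}<0
\]
for large $n$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:partite}}\label{sec:partite}

We may assume $n\ge t$, as otherwise no family satisfies the hypothesis. Let $M=n-t+1$, and for $x\in[0,1]$ define
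\[
  f(x)=\frac x{M-(M-1)x}.
\]
Then $f$ is strictly increasing, with $f(0)=0$, $f(1)=1$ and $f(M/n)=1/t$. For $\cF\subseteq[n]^k$, write $\lambda(\cF)=1-|\cF|/n^k$. The hypothesis of Theorem~\ref{thm:partite} says that $\lambda(\cF_j)<M/n$, so the theorem follows from the next one.

\begin{theorem}\label{thm:partite2}
If $\cF_1,\dots,\cF_t\subseteq[n]^k$ satisfy $\sum_jf(\lambda(\cF_j))<1$, then they have a rainbow matching.
\end{theorem}

We allocate one part at a time, letting the players choose in a random order. The first lemma constructs the order, and the second bounds a player's expected cost.

\begin{lemma}[Orders]\label{lem:order}
Let $d_1,\dots,d_t>0$ have sum at most $1$. Then there is a random permutation $\sigma$ of $[t]$ with $\PP(\sigma(j)\le r)\ge\min\{1,rd_j\}$ for all $j$ and all integers $r\ge0$.
\end{lemma}

\begin{proof}
For $0\le r\le t$, let $\tau_r$ be the least $\tau\ge0$ with $\sum_j\min\{1,\tau d_j\}=r$. Then $\tau_r\ge r$. The matrix with entries $\min\{1,\tau_rd_j\}-\min\{1,\tau_{r-1}d_j\}$, for $j,r\in[t]$, is doubly stochastic. By Birkhoff's theorem, these entries are the probabilities $\PP(\sigma(j)=r)$ for some random permutation $\sigma$. Summing over $r$ gives the required bound.
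\end{proof}

\begin{lemma}[Ranks]\label{lem:rank}
Let $0\le x_1\le\dots\le x_n\le1$ have mean $\lambda$, and put $\ell=n/(1+(M-1)f(\lambda))$. Then
\[
  \frac1\ell\int_0^\ell f(x_{\lceil\theta\rceil})\,d\theta\le f(\lambda).
\]
\end{lemma}

\begin{proof}
We have $\ell=n(M-(M-1)\lambda)/M$ and $n-\ell=n(M-1)\lambda/M$. Let $y=x_{\lceil\ell\rceil}$. As the $x_r$ are non-decreasing,
\[
  \int_0^\ell x_{\lceil\theta\rceil}\,d\theta\le n\lambda-(n-\ell)y=\frac{n\lambda}M\big(M-(M-1)y\big).
\]
Also $f(x)\le x/(M-(M-1)y)$ for $x\le y$. So the average in the statement is at most $n\lambda/(M\ell)=f(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partite2}]
We use induction on $k$. For $k=0$ each $\lambda(\cF_j)$ is $0$ or $1$. The hypothesis then forces all of them to be $0$, so every family contains the empty tuple.

Let $k\ge1$. For $v\in[n]$, let $\cF_j(v)=\{A\in[n]^{k-1}:(A,v)\in\cF_j\}$. List the numbers $\lambda(\cF_j(v))$ in order as $x_{j,1}\le\dots\le x_{j,n}$, noting that their mean is $\lambda(\cF_j)$. Put
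\[
  d_j=\frac{1+(M-1)f(\lambda(\cF_j))}n,\qquad\text{so that}\qquad\sum_jd_j\le\frac{t+M-1}n=1.
\]
Take $\sigma$ from Lemma~\ref{lem:order}. In increasing order of $\sigma(j)$, let player $j$ choose an unused $v_j\in[n]$ minimising $\lambda(\cF_j(v_j))$. Then $\lambda(\cF_j(v_j))\le x_{j,\sigma(j)}$.

By Lemma~\ref{lem:order}, $\sigma(j)$ is stochastically dominated by $\lceil\theta\rceil$, where $\theta$ is uniform on $(0,1/d_j]$. So by Lemma~\ref{lem:rank}, the expectation of $f(\lambda(\cF_j(v_j)))$ is at most $f(\lambda(\cF_j))$. Hence for some distinct $v_1,\dots,v_t$ we have $\sum_jf(\lambda(\cF_j(v_j)))<1$. By induction the families $\cF_j(v_j)$ have a rainbow matching, and we extend it by $v_1,\dots,v_t$.
\end{proof}

\section{Concluding remarks}

\paragraph{The remaining range}
It is natural to expect that Theorem~\ref{thm:biased} holds for all $p\le1/t$. This would be best possible, as for $p>1/t$ the subsets of $V$ of size more than $|V|/t$ have miss probability $o(1)$ and contain no $t$ disjoint members. We have not proved this. The constant $3/4$ in our argument comes from Lemma~\ref{lem:growth}(2). We suspect that reaching $p=1/t$ needs a potential that is not a sum of individual costs.

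\paragraph{Dense colourings}
For graphs, one sparse and one dense construction solve the Ramsey--Tur\'an problem for all $n$~\cite{KM}. Their direct analogues do not suffice for hypergraphs. Let $k=3$, $\vt=(t,t)$ and $n=4t-1$ with $t\ge2$. Take disjoint sets $X_1,X_2$ of size $2t-1$, and give a triple colour $j$ if it has at least two vertices in $X_j$. This omits $(2t-1)^2$ triples. The sparse construction omits $\binom{2t+1}3$ triples, and a clique on $3t-1$ vertices together with $t-1$ stars omits $\binom{3t-1}2$; both numbers are larger. The hypergraph problem for general $n$ remains open.

\paragraph{Counting cliques}
The results of~\cite{KM} allow one to count cliques of any fixed order in place of edges. It would be interesting to find a cost function that does the same for hypergraphs.

\end{document}
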